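\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[a4paper,text={160mm,240mm},centering]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\def\Spec{\mathrm{Spec}}
\def\Frac{\mathrm{Frac}}
\def\cO{\mathcal{O}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}

\begin{document}

\title{Milnor symbols and higher Hasse principles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hasse principle for the Galois cohomology of function fields of any dimension over any henselian field of rank one, in all degrees larger than the dimension. The proof rests on a weak approximation theorem for Milnor $K$-theory.
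\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A cohomological Hasse principle asserts that a Galois cohomology class of a function field vanishes as soon as it vanishes over suitable henselian fields. Statements of this kind link ideles with \'etale cohomology in higher dimensional class field theory. In the treatment of Kerz and Zhao \cite{KZ} they enter through the known cases of Kato's conjecture. They have had two main sources. Weight arguments work in every dimension, but in the top cohomological degree and over special ground fields. Patching works in all degrees $\geq 2$ and over any complete discretely valued field, but for curves. In this paper we remove both restrictions.

Let $K$ be a field which is henselian for a nontrivial non-archimedean absolute value, and let $n$ be invertible in $K$. Let $F$ be a finitely generated extension of $K$ of transcendence degree $e$. We write $\Omega(F/K)$ for the set of absolute values of $F$ extending that of $K$, and $F_v$ for the henselization at $v$. Our main result, Theorem~\ref{thm.main}, says that
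\[
H^m(F,\mu_n^{\otimes (m-1)})\longrightarrow \prod_{v\in\Omega(F/K)}H^m(F_v,\mu_n^{\otimes (m-1)})
\qquad\text{is injective for all } m>e .
\]
The bound is optimal for every $e\geq 1$. The residue field of $K$ is arbitrary, its characteristic may divide $n$, and no regular model is assumed. If the valuation ring of $K$ is an excellent discrete valuation ring in which $n$ is invertible, the divisorial valuations suffice (Theorem~\ref{thm.div}). The theorem relates to earlier work as follows.

\begin{itemize}
\item[(i)] For $e=1$ and $K$ complete and discretely valued it is a form of the local-global principle of Harbater, Hartmann and Krashen \cite{HHK}. Patching was carried over to Berkovich curves, and to neighbourhoods of fibres of relative curves, by Mehmeti \cite{Me1,Me2}.
\item[(ii)] For $K$ a local field, $m=e+2$ and $n$ prime to the residue characteristic it is a valuation theoretic form of the top degree case of Kato's conjecture, due to Kato \cite{Ka} for $e=1$ and to Kerz and Saito \cite{KS} in general. For the analogue over a separably closed residue field see \cite{SS}.
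\item[(iii)] For $e\geq 2$ we know of no earlier general result below the cohomological dimension of $F$, or for an arbitrary residue field. This already concerns $H^3$ of a surface over a $p$-adic field. Consequences for norms and quadratic forms are given in Section~\ref{sec.appl}.
\end{itemize}

Our second result, Theorem~\ref{thm.wa}, holds over any field $E$. Let $F/E$ be finitely generated of transcendence degree $\delta$, and let $\Sigma$ be a finite set of inequivalent nontrivial absolute values of $E$. Then
\[
K^M_j(F)/n\longrightarrow\prod_{\eta\in\Sigma}K^M_j(F\otimes_EE_\eta)/n
\qquad\text{is surjective for all } j>\delta .
\]
For $\delta=0$ this follows from classical weak approximation. For $\delta>0$ it is not enough to approximate the entries of a symbol, since this moves their divisors and so changes the residues.

The argument has three steps.

\smallskip

{\em Step 1}: Consider a symbol whose entries are nowhere simultaneously $0$ or $\infty$. We connect it to zero by a one-parameter family which is constant over the henselizations of both end points. The construction treats one entry at a time, and enlarges the parameter space at each stage. A moving lemma reduces every symbol with algebraically dependent entries to this case. See Section~\ref{sec.symbols}.

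\smallskip

{\em Step 2}: Specializing the parameter gives weak approximation. The family lives over the ground field, so the residue characteristic plays no role. See Section~\ref{sec.wa}.

\smallskip

{\em Step 3}: We view $F$ as an extension of $K(t)$ and localize on the Berkovich projective line. The obstruction to gluing is the first cohomology group of a sheaf, which vanishes by Step 2. The stalks are treated by induction on $e$. See Section~\ref{sec.hasse}.

\smallskip

Several ideas are borrowed. Lemma~\ref{lem.rigid} is a variant of the rigidity arguments of \cite{Ga,SV}. The moving lemma is modelled on Bloch's subdivision of cubes \cite{Bl}; identities like \eqref{eq.subdiv} appear in \cite{ShV}, and the algorithm we use is a standard one for monomial ideals, cf.~\cite{Go}. Deducing a Hasse principle from a factorization in one degree lower is the method of \cite{HHK}. That weights at least the dimension should behave well over a henselian base is a theme of \cite{KEW}.

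\section{Milnor symbols and henselizations}\label{sec.symbols}

\subsection{Notation}
We fix an integer $n\geq 1$ which is invertible on all schemes whose cohomology we take. We abbreviate
\[
H^i(X,j)=H^i(X_{\text{\'et}},\mu_n^{\otimes j}).
\]
For units $f_1,\dots,f_j$ on $X$, the symbol $\{f_1,\dots,f_j\}$ also denotes the cup product of their Kummer classes in $H^j(X,j)$. For a field $F$ the norm residue theorem of Rost and Voevodsky \cite{V2} gives $K^M_j(F)/n\cong H^j(F,j)$. We only use that $H^j(F,j)$ is generated by symbols, apart from restating results in terms of Milnor $K$-groups.

An \'etale neighbourhood of a point $x\in X$ is an \'etale morphism $V\to X$ with $V$ affine, together with a point over $x$ having the same residue field.

\subsection{Functions congruent to one}
Let $B$ be a noetherian henselian local ring, let $P=\PP^1_B$, and let $P_0$ be the closed fibre. Let $\Xi\subset P_0$ be a finite set of closed points and $W\subset P$ an open subscheme containing $P_0\setminus \Xi$. Let $\pi\colon V\to P$ be a disjoint union of \'etale neighbourhoods of the points of $\Xi$.

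\begin{lemma}\label{lem.rigid}
Let $\psi\in\cO(W)^\times$ be equal to $1$ on $P_0\setminus\Xi$. Let $Z\to W$ be a morphism such that $V_Z=V\times_PZ$ is finite over $Z$. If $\gamma\in H^i(Z,j)$ vanishes on $V_Z$, then $\{\psi\}\cup\gamma=0$ in $H^{i+1}(Z,j+1)$.
\end{lemma}

\begin{proof}
Let $\jmath\colon W\to P$ and $\imath\colon P_0\to P$ be the inclusions. For a torsion sheaf $\cG$ on $P$ put $\Phi(\cG)=\imath^*R\jmath_*\jmath^*\cG$. This complex agrees with $\cG$ on $P_0\setminus\Xi$, and $H^1(W,\cG)=H^1(P_0,\Phi(\cG))$ by proper base change. We get an exact sequence, functorial in $\cG$,
\[
\bigoplus_{x\in\Xi}H^1_x(P_0,\Phi(\cG))\to H^1(W,\cG)\to H^1(P_0\setminus\Xi,\cG).
\]
For $\cG=\mu_n$ the class $\{\psi\}$ comes from the left hand group.

By excision, $H^1_x(P_0,\Phi(\cG))$ depends only on the restriction of $\cG$ to $\Spec(\cO^h_{P,x})$. Over this scheme $\pi$ has a section, so the trace $\pi_!\mu_n\to\mu_n$ has a right inverse. It follows that $\{\psi\}$ is the trace of a class in $H^1(W,\pi_!\mu_n)$.

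Now pull back to $Z$. As $V_Z\to Z$ is finite \'etale, we find that $\{\psi\}|_Z$ is the corestriction of a class $\theta\in H^1(V_Z,1)$. The projection formula gives $\{\psi\}\cup\gamma=\mathrm{cor}(\theta\cup\gamma|_{V_Z})=0$.
\end{proof}

\subsection{Cutting a symbol}
Let $k$ be an infinite field, $S$ a quasi-projective $k$-scheme and $\Sigma\subset S(k)$ a finite set. Let $L$ be a field and $Z=\Spec(L)\to S$ a morphism, not necessarily dominant. For $s\in\Sigma$ we put
\[
Z_s=Z\times_S\Spec(\cO^h_{S,s}).
\]
This scheme may be empty.

\begin{definition}\label{def.corner}
A tuple $(f_1,\dots,f_j)$ of elements of $L^\times$ avoids the corners over $\Sigma$ if the closure $X$ of the image of $Z\to S\times(\PP^1)^j$ is disjoint from $\Sigma\times\{0,\infty\}^j$. If $S=\Sigma=\Spec(k)$ we say that it avoids the corners over $k$.
\end{definition}

\begin{proposition}\label{prop.cut}
Assume that $(f_1,\dots,f_j)$ avoids the corners over $\Sigma$, and let $\Sigma=\Sigma_1\sqcup\Sigma_0$ be a partition. Then there is $\sigma\in H^j(Z,j)$ such that
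\[
\sigma|_{Z_s}=\{f_1,\dots,f_j\}|_{Z_s}\quad (s\in\Sigma_1),\qquad\qquad \sigma|_{Z_s}=0\quad (s\in\Sigma_0).
\]
\end{proposition}

\begin{proof}
We use induction on $j$, for all $S$ and $\Sigma$ at once. If $j=0$, the hypothesis says that all $Z_s$ are empty, and there is nothing to prove.

Let $j\geq 1$ and write $t=f_1$ and $\beta=\{f_2,\dots,f_j\}$. We may assume that $Z\to S$ factors through the semi-local ring $\cO_{S,\Sigma}$, since otherwise all $Z_s$ are empty. We may also assume that its image is not a point of $\Sigma$. Indeed, in that case only one $Z_s$ is nonempty and we take $\sigma=\{f_1,\dots,f_j\}$ or $\sigma=0$.

\smallskip

{\em Cutting $\beta$.} Put $S'=S\times\PP^1$ and map $Z$ to $S'$ by means of $t$. The set $X\cap(\Sigma\times\PP^1\times\{0,\infty\}^{j-1})$ is closed in a finite disjoint union of projective lines and misses the point $0$ on each of them. So it is finite. We can therefore choose $c\in k^\times$ such that $(f_2,\dots,f_j)$ avoids the corners over
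\[
\Sigma'=\Sigma\times\{0,\infty,c\}\subset S'(k).
\]
For $x\in\Sigma'$ put $Z_x=Z\times_{S'}\Spec(\cO^h_{S',x})$. By induction there is $\tilde\beta\in H^{j-1}(Z,j-1)$ with
\begin{equation}\label{eq.germs}
\begin{aligned}
(\beta-\tilde\beta)|_{Z_x}&=0 &&\text{for } x\in(\Sigma_1\times\{0,\infty\})\cup(\Sigma_0\times\{c\}),\\
\tilde\beta|_{Z_x}&=0 &&\text{for } x\in(\Sigma_0\times\{0,\infty\})\cup(\Sigma_1\times\{c\}).
\end{aligned}
\end{equation}
By a limit argument each of these equations already holds on $Z\times_{S'}V_x$ for some \'etale neighbourhood $V_x$ of $x$. Note that $Z\times_{S'}V_x$ is finite over $Z$, because $L$ is a field.

\smallskip

{\em Two fractional linear functions.} Let $T_0,T_1$ be homogeneous coordinates on $\PP^1$, with $t=T_1/T_0$. For $a\in\cO_{S,\Sigma}$ consider the linear forms
\[
N_a=T_1-(1-a)cT_0,\qquad D_a=aT_0+(1-a)(T_1-cT_0).
\]
Thus $(N_1,D_1)=(T_1,T_0)$ and $N_0=D_0=T_1-cT_0$. Choose $a$ with $a(s)=i$ for $s\in\Sigma_i$.

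We may assume that $N_a,D_a,N_{1-a},D_{1-a}$ do not vanish on $Z$. To see this, note that their values at $(T_0,T_1)=(1,t)$ are nonzero polynomials in $a$ over $L$. Some element $g$ of the Jacobson radical of $\cO_{S,\Sigma}$ has nonzero image in $L$, and we replace $a$ by $a+\kappa g$ for a general $\kappa\in k$.

Put $\psi_1=N_a/D_a$ and $\psi_0=N_{1-a}/D_{1-a}$. Let $s\in\Sigma_i$ and $B=\cO^h_{S,s}$. On $\PP^1_B$ we have:
\begin{itemize}
\item[(a)] $\psi_i/t$ is a unit outside four sections, which pass through $(s,0)$ or $(s,\infty)$, and it equals $1$ on the rest of the closed fibre;
\item[(b)] $\psi_{1-i}$ is a unit outside two sections, which pass through $(s,c)$, and it equals $1$ on the rest of the closed fibre.
\end{itemize}
The image of $Z_s\to\PP^1_B$ meets none of these sections. So Lemma~\ref{lem.rigid} applies to $Z_s$, to these functions and their inverses, and to the base changes of the $V_x$.

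\smallskip

{\em The class $\sigma$.} We define
\[
\sigma=\{t/\psi_0\}\cup\tilde\beta+\{\psi_1\}\cup(\beta-\tilde\beta).
\]
Let $s\in\Sigma_0$. The first term vanishes on $Z_s$ by (a) and the second line of \eqref{eq.germs}. The second term vanishes on $Z_s$ by (b) and the first line of \eqref{eq.germs}.

Let $s\in\Sigma_1$. We have
\[
\sigma-\{t\}\cup\beta=-\{\psi_0\}\cup\tilde\beta+\{\psi_1/t\}\cup(\beta-\tilde\beta).
\]
The first term vanishes on $Z_s$ by (b) and the second line of \eqref{eq.germs}. The second term vanishes on $Z_s$ by (a) and the first line of \eqref{eq.germs}.
\end{proof}

\subsection{A moving lemma}
Let $F$ be a field and let $x,y\in F\setminus\{0,1\}$ be distinct. In $K^M_2(F)$ we have
\begin{equation}\label{eq.subdiv}
\{1-x,1-y\}=\{1-x,1-y/x\}+\{1-x/y,1-y\}.
\end{equation}
Indeed, the Steinberg relation for $(1-x)/(1-y)$ reads
\[
\{1-x,1-y\}=\{1-x,x-y\}-\{1-y,x-y\}+\{1-y,-1\}.
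\]
Now insert $x-y=x(1-y/x)$ in the first term on the right and $x-y=-y(1-x/y)$ in the second.

\begin{proposition}\label{prop.move}
Let $k\subset F$ be an infinite subfield, and let $f_1,\dots,f_j\in F^\times$ be algebraically dependent over $k$. Then $\{f_1,\dots,f_j\}\in K^M_j(F)$ is a $\Z$-linear combination of symbols of the following two kinds:
\begin{itemize}
\item[(i)] symbols with an entry in $k^\times$;
\item[(ii)] symbols whose entries avoid the corners over $k$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose a nonzero polynomial $G\in k[T_1,\dots,T_j]$ with $G(f_1,\dots,f_j)=0$. Let $M\cong\Z^j$ be the group of Laurent monomials in the $T_i$. Let $\lambda\in(k^\times)^j$, and for $u\in M$ write $u(\lambda f)=u(\lambda_1f_1,\dots,\lambda_jf_j)$. For an ordered basis $\mathbf u=(u_1,\dots,u_j)$ of $M$ put
\[
[\mathbf u]=\{1-u_1(\lambda f)^{-1},\dots,1-u_j(\lambda f)^{-1}\}.
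\]
Only finitely many bases will occur, and they will depend on $G$ alone. We take $\lambda$ general, so that all these symbols are defined.

Modulo symbols of kind (i), our symbol equals $\{-\lambda_1f_1,\dots,-\lambda_jf_j\}$. Since $-x=(1-x)/(1-x^{-1})$, the latter is a signed sum of the symbols $[T_1^{\pm1},\dots,T_j^{\pm1}]$. For $r\neq s$, equation \eqref{eq.subdiv} gives
\begin{equation}\label{eq.star}
[\mathbf u]=[\mathbf u']+[\mathbf u''],
\end{equation}
where $\mathbf u'$ arises from $\mathbf u$ by replacing $u_s$ with $u_s/u_r$, and $\mathbf u''$ by replacing $u_r$ with $u_r/u_s$.

We claim that finitely many applications of \eqref{eq.star} lead to bases in which any two monomials of $G$ are comparable. By this we mean that the exponents $(a_1,\dots,a_j)$ of their quotient are all $\geq 0$ or all $\leq 0$. Passing to $\mathbf u'$ replaces $a_r$ by $a_r+a_s$, and passing to $\mathbf u''$ replaces $a_s$ by $a_r+a_s$. So comparable monomials stay comparable, and it suffices to treat one pair. If both signs occur, choose $r,s$ with $a_r$ maximal and $a_s$ minimal. Then $a_s<a_r+a_s<a_r$. Hence in both new bases the pair
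\[
(\max a_i-\min a_i,\ \text{number of $a_i$ equal to the maximum or the minimum})
\]
is lexicographically smaller. This proves the claim.

In each of the resulting bases, $G$ is a Laurent monomial times a polynomial $Q(u_1,\dots,u_j)$ with $Q(0)\neq 0$. So the point $w=(u_i(\lambda f))_i\in\A^j(F)$ lies on the hypersurface
\[
Q\bigl(w_1/u_1(\lambda),\dots,w_j/u_j(\lambda)\bigr)=0 .
\]
For $\epsilon\in\{0,1\}^j$, the expression $Q(\epsilon_1/u_1(\lambda),\dots,\epsilon_j/u_j(\lambda))$ is a Laurent polynomial in $\lambda$ with constant term $Q(0)$. For general $\lambda$ the hypersurface therefore misses $\{0,1\}^j$. The automorphism $w\mapsto 1-w^{-1}$ of $\PP^1$ sends $\{1,0\}$ to $\{0,\infty\}$, so $[\mathbf u]$ is of kind (ii).
\end{proof}

\section{Weak approximation for Milnor $K$-theory}\label{sec.wa}

Let $E$ be a field. For a nontrivial absolute value $\eta$ of $E$, possibly archimedean, let $E_\eta$ be the separable closure of $E$ in its completion. In the non-archimedean case this is the henselization. We fix a finite nonempty set $\Sigma$ of pairwise inequivalent nontrivial absolute values of $E$, and a finitely generated extension $F/E$ of transcendence degree $\delta$. Each ring $F\otimes_EE_\eta$ is a finite product of fields.

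\subsection{Global classes}

\begin{proposition}\label{prop.global}
Let $\Sigma=\Sigma_1\sqcup\Sigma_0$ be a partition and let $j>\delta$. For every $\xi\in H^j(F,j)$ there is a class in $H^j(F,j)$ which equals $\xi$ over $F\otimes_EE_\eta$ for $\eta\in\Sigma_1$ and vanishes over $F\otimes_EE_\eta$ for $\eta\in\Sigma_0$.
\end{proposition}

\begin{proof}
The classes $\xi$ with this property form a subgroup. The group $H^j(F,j)$ is generated by symbols, and their entries are algebraically dependent over the infinite field $E$. So it suffices to treat the two kinds of symbols in Proposition~\ref{prop.move}.

Suppose $\xi$ has an entry $u\in E^\times$. We replace it by an element of $E^\times$ which is close to $u$ at $\Sigma_1$ and close to $1$ at $\Sigma_0$. This works because the $n$-th powers are open in $E_\eta^\times$.

Suppose the entries of $\xi$ avoid the corners over $E$. Let $\tau$ be the coordinate on $S=\A^1_E$ and let $L=F(\tau)$. The same entries then avoid the corners over $\{0,1\}\subset S(E)$. By Proposition~\ref{prop.cut} and a limit argument we obtain
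\begin{itemize}
\item a dense open subscheme $U\subset\A^1_F$ and a class $\sigma\in H^j(U,j)$,
\item \'etale neighbourhoods $V_0$ of $0$ and $V_1$ of $1$ in $S$,
\end{itemize}
such that $\sigma=\xi$ on $U\times_SV_1$ and $\sigma=0$ on $U\times_SV_0$.

By the inverse function theorem, every element of $E$ which is $\eta$-close to $i\in\{0,1\}$ lifts to a point of $V_i(E_\eta)$. By the approximation theorem there are infinitely many $\tau_0\in E$ which are this close to $i$ for all $\eta\in\Sigma_i$ and $i=0,1$. Choose one which lies in $U(F)$. For $\eta\in\Sigma_i$, the morphism $\Spec(F\otimes_EE_\eta)\to U$ given by $\tau_0$ factors through $U\times_SV_i$. Hence the specialization $\sigma(\tau_0)\in H^j(F,j)$ has the required property.
\end{proof}

\subsection{Local classes}

\begin{theorem}\label{thm.wa}
For $j>\delta$ the restriction map
\[
H^j(F,j)\to\prod_{\eta\in\Sigma}H^j(F\otimes_EE_\eta,j)
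\]
is surjective.
\end{theorem}

\begin{proof}
Let $\eta_1\in\Sigma$ and $\xi\in H^j(F\otimes_EE_{\eta_1},j)$. We have to find a global class which equals $\xi$ at $\eta_1$ and vanishes at the other elements of $\Sigma$.

The class $\xi$ comes from some $\xi'\in H^j(F\otimes_EE',j)$, where $E'\subset E_{\eta_1}$ is finite over $E$. The induced absolute value $\eta_1'$ of $E'$ satisfies $E'_{\eta'_1}=E_{\eta_1}$. Let $\Sigma'$ be the set of all extensions of elements of $\Sigma$ to $E'$. Apply Proposition~\ref{prop.global} over $E'$ to each factor of $F\otimes_EE'$. We get $\sigma\in H^j(F\otimes_EE',j)$ which equals $\xi'$ at $\eta_1'$ and vanishes at the rest of $\Sigma'$. Since $E'\otimes_EE_\eta=\prod_{\eta'|\eta}E'_{\eta'}$, the corestriction of $\sigma$ to $F$ is the desired class.
\end{proof}

\begin{remark}
The bound is optimal if $n>1$ and $\Sigma$ has at least two elements. For $F=E(t_1,\dots,t_\delta)$ and $j=\delta$, the iterated residue along $t_1,\dots,t_\delta$ of a global class is an element of $\Z/n\Z$ which does not depend on $\eta$.
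\end{remark}

\section{The Hasse principle over henselian fields}\label{sec.hasse}

In this section $K$ is henselian for a nontrivial non-archimedean absolute value, and $n$ is invertible in $K$.

\subsection{Localization on the projective line}
Let $\hat K$ be the completion of $K$ and let $E=K(t)$. Let $Y$ be the topological space of the Berkovich projective line over $\hat K$. It is compact Hausdorff. Every point has a basis of closed neighbourhoods whose boundary is a finite set of points of type 2 or 3, see \cite[\S 4.2]{Be1}. In particular $Y$ has cohomological dimension $\leq 1$.

To a point $y\in Y$ we attach a henselian field $E_y$, according to its image in the scheme $\PP^1_K$.
\begin{itemize}
\item[(i)] If $y$ lies over the generic point, it is an absolute value of $E$ extending that of $K$, and $E_y$ is the henselization. This case includes all points of type 2 and 3. Distinct points give inequivalent absolute values.
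\item[(ii)] If $y$ lies over a closed point $x$, we put $E_y=\Frac(\cO^h_{\PP^1_K,x})$. It carries a discrete valuation which is trivial on $K$. Every closed point $x$ occurs.
\end{itemize}

\begin{proposition}\label{prop.leray}
Let $F/E$ be finitely generated and let $j\in\Z$. There are sheaves $\cG^q$ on $Y$ with stalks $\cG^q_y=H^q(F\otimes_EE_y,j)$, and exact sequences
\begin{equation}\label{eq.leray}
0\to H^1(Y,\cG^{q-1})\to H^q(F,j)\to H^0(Y,\cG^q)\to 0,
\end{equation}
in which the last map induces the restriction maps on stalks.
\end{proposition}

\begin{proof}
Let $g\colon\Spec(F)\to\PP^1_K$ be the natural map and put $\cF=Rg_*\mu_n^{\otimes j}$. The fields $K$ and $\hat K$ have the same absolute Galois group. So proper base change gives
\[
R\Gamma(F,\mu_n^{\otimes j})=R\Gamma(\PP^1_K,\cF)=R\Gamma(\PP^1_{\hat K},\cF).
\]
On a proper $\hat K$-scheme, the \'etale cohomology of any torsion sheaf agrees with that of its analytification \cite[Theorem 7.1.1]{Be2}, cf.\ \cite[Theorem 3.7.2]{Hu}. No condition on the residue characteristic is needed here.

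Let $\rho$ be the morphism from the analytic \'etale site to $Y$, and put $\cG^q=R^q\rho_*\cF^{\rm an}$. The Leray spectral sequence gives \eqref{eq.leray}. By \cite[Proposition 4.2.4]{Be2}, the stalk $\cG^q_y$ is the Galois cohomology $H^q(\mathcal H(y),\cF)$ of the completed residue field.

In case (i), $\mathcal H(y)$ is the completion of $E_y$, so the stalk is $H^q(E_y,\cF)$. In case (ii), $\mathcal H(y)$ is the completion of the henselian field $K(x)$, so the stalk is $H^q(K(x),\cF)=H^q(\cO^h_{\PP^1_K,x},\cF)$. In both cases we obtain $H^q(F\otimes_EE_y,j)$, since $Rg_*$ commutes with limits of \'etale base changes.
\end{proof}

\begin{corollary}\label{cor.line}
Assume that $F/K$ has transcendence degree $e$, and let $m>e$. Then the map
\[
H^m(F,m-1)\to\prod_{y\in Y}H^m(F\otimes_EE_y,m-1)
\]
is injective.
\end{corollary}

\begin{proof}
We take $j=m-1$ and have to show that every torsor under $\cG=\cG^{m-1}$ is trivial. The extension $F/E$ has transcendence degree $e-1<j$. By Theorem~\ref{thm.wa}, a global section of $\cG$ can be given arbitrary germs at finitely many points of type 2 or 3.

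Cover $Y$ by closed sets $Y_1,\dots,Y_r$ over which the torsor has sections, and whose boundaries are finite sets of such points. Suppose we have a section over $Y'=Y_1\cup\dots\cup Y_{i-1}$. The closed set $Y''=Y_i\setminus\mathrm{int}(Y')$ meets $Y'$ in a subset of the finite set $\partial Y'$. Translate the section over $Y''$ by a global section of $\cG$, so that it agrees with the section over $Y'$ on $Y'\cap Y''$. The two then glue to a section over $Y'\cup Y_i$. By induction the torsor is trivial.
\end{proof}

\begin{corollary}\label{cor.gauss}
Let $a\in H^m(K,j)$ and $b\in H^{m-1}(K,j-1)$. Let $y\in Y$ be the Gauss point with centre $0$ and some radius $r>0$. If $\gamma=a+\{t\}\cup b$ vanishes over $E_y$, then $a=0$ and $b=0$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop.leray} with $F=E$. The closure of the open disc $\Delta=\{|t|<r\}$ is $\Delta\cup\{y\}$, and $\gamma$ vanishes near $y$. So there is a section of $\cG^m$ which equals $\gamma$ on $\Delta$ and $0$ outside $\Delta$. By \eqref{eq.leray} it comes from a class $\gamma'\in H^m(E,j)$.

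This class is unramified at all closed points of $\PP^1_K$ other than $0$, and it vanishes over the henselization at $\infty$. We use Faddeev's exact sequence \cite[Part I, \S 9]{GMS}. It shows first that the residue at $0$, which is $b$, vanishes. It then shows that $\gamma'$ is constant, hence zero. Evaluating at $0$ gives $a=0$.
\end{proof}

\subsection{The main theorems}
Let $F/K$ be finitely generated of transcendence degree $e$.

\begin{theorem}\label{thm.main}
For $m>e$ the restriction map
\[
H^m(F,m-1)\to\prod_{v\in\Omega(F/K)}H^m(F_v,m-1)
\]
is injective.
\end{theorem}

We call $v\in\Omega(F/K)$ divisorial if its residue field has transcendence degree $e$ over the residue field of $K$.

\begin{theorem}\label{thm.div}
Assume that the valuation ring $R$ of $K$ is an excellent discrete valuation ring in which $n$ is invertible. For $m>e$, a class in $H^m(F,m-1)$ which vanishes over $F_v$ for all divisorial $v\in\Omega(F/K)$ is zero.
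\end{theorem}

We prove the two theorems together. Let $(A_e)$ and $(B_e)$ denote Theorem~\ref{thm.main} and Theorem~\ref{thm.div} in transcendence degree $e$, for all $K$, $F$ and $m$.

\begin{proposition}\label{prop.AB}
$(A_e)$ implies $(B_e)$.
\end{proposition}

\begin{proof}
Let $\alpha$ be a class as in $(B_e)$. We may assume that $n$ is a power of a prime $\ell$. By Gabber's theorem on alterations \cite[Expos\'e X, Theorem 2.4]{ILO} there are
\begin{itemize}
\item a finite extension $F'/F$ of degree prime to $\ell$,
\item a regular flat projective $R$-scheme $X$ with function field $F'$,
\item a simple normal crossing divisor $D\subset X$ containing the special fibre,
\end{itemize}
such that $\alpha_{F'}$ extends to $X\setminus D$. Restriction to $F'$ is injective and preserves the hypothesis, so we may assume $F'=F$.

Let $x$ be a point of the special fibre and put $\cO=\cO^h_{X,x}$. Choose regular parameters $t_1,\dots,t_c$ of $\cO_{X,x}$ such that $D$ is given by $t_1\cdots t_s=0$. By absolute purity \cite[Expos\'e XVI, \S 3.1]{ILO}, on $\Spec(\cO)\setminus D$ we can write
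\[
\alpha=\sum_{I\subset\{1,\dots,s\}}\{t_I\}\cup a_I ,
\]
where $\{t_I\}$ is the symbol of the $t_i$ with $i\in I$, and each $a_I$ is a class on $\cO$, or equivalently on $k(x)$.

Let $w$ be the order valuation of $\cO_{X,x}$. Its residue field is $k(x)(t_2/t_1,\dots,t_c/t_1)$, so $w$ is divisorial by the dimension formula. Hence $\alpha$ vanishes over $F_w\supset\cO$. Compose $w$ successively with the discrete valuations defined by $t_2/t_1,\dots,t_c/t_1$. We get a valuation with residue field $k(x)$, whose value group is freely generated by the values of $t_1,\dots,t_c$. The cohomology of its henselization is free over that of $k(x)$ on the symbols $\{t_I\}$, $I\subset\{1,\dots,c\}$. So all $a_I$ vanish, and $\alpha$ is zero on $\Spec(\cO)\setminus D$.

Now let $v\in\Omega(F/K)$ be arbitrary. It has a centre $x$ in the special fibre, and $\Spec(F_v)\to X$ factors through $\Spec(\cO^h_{X,x})\setminus D$. Thus $\alpha$ vanishes over $F_v$, and $(A_e)$ gives $\alpha=0$.
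\end{proof}

By a prime divisor of $F/K$ we mean a discrete valuation of $F$ which is trivial on $K$ and whose residue field has transcendence degree $e-1$. Its valuation ring is essentially of finite type over $K$.

\begin{proposition}\label{prop.horizontal}
Let $m>e\geq 1$. Assume $(A_{e-1})$, and assume that $K$ is perfect. If $\alpha\in H^m(F,m-1)$ vanishes over $F_v$ for all $v\in\Omega(F/K)$, then it vanishes over the henselization $F_w$ at every prime divisor $w$ of $F/K$.
\end{proposition}

\begin{proof}
Let $L$ be the residue field of $w$ and $t$ a uniformizer. Lift a separating transcendence basis of $L/K$ to $\cO_w$. By Hensel's lemma this gives a $K$-isomorphism between $\cO^h_w$ and the henselization of $L[t]_{(t)}$. Over $F_w$ we can write
\[
\alpha=a+\{t\}\cup b,\qquad a\in H^m(L,m-1),\quad b\in H^{m-1}(L,m-2).
\]
There is a connected \'etale neighbourhood $V$ of $0\in\A^1_L$ such that $F\subset L(V)\subset F_w$ and such that this equation holds over $L(V)$.

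Let $u\in\Omega(L/K)$. Let $M$ be the henselization of $L_u(t)$ at the Gauss absolute value with $|t|=r$. If $r$ is small, Hensel's lemma lifts the point $t\in\A^1_L(M)$ to $V$. As $t$ is transcendental over $L$, we get an $L(t)$-embedding $L(V)\subset M$. The absolute value of $M$ restricts to some $v\in\Omega(F/K)$, and $F_v\subset M$. So $a+\{t\}\cup b$ vanishes over $M$. By Corollary~\ref{cor.gauss}, applied over $L_u$, the classes $a$ and $b$ vanish over $L_u$.

This holds for all $u$. Since $m-1>e-1$, assertion $(A_{e-1})$ for $L/K$ gives $a=0$ and $b=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm.main} and \ref{thm.div}]
By Proposition~\ref{prop.AB} it is enough to prove $(A_e)$, which we do by induction. If $e=0$, then $F$ is henselian and there is nothing to show.

Let $e\geq 1$, and let $\alpha\in H^m(F,m-1)$ vanish over all $F_v$. Purely inseparable extensions change neither the cohomology nor the set of absolute values, so we may assume that $K$ is perfect. Choose $t\in F$ transcendental over $K$ and put $E=K(t)$. By Corollary~\ref{cor.line} it suffices to show that $\alpha$ vanishes over each factor $F'$ of $F\otimes_EE_y$, for each $y\in Y$. Such a field $F'$ is algebraic over $F$, and finitely generated of transcendence degree $e-1$ over $E_y$.

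Suppose $y$ lies over the generic point of $\PP^1_K$. Every $v'\in\Omega(F'/E_y)$ restricts to some $v\in\Omega(F/K)$, and $F_v\subset F'_{v'}$. So $\alpha_{F'}=0$ by $(A_{e-1})$ over the ground field $E_y$.

Suppose $y$ lies over a closed point $x$. The valuation ring of $E_y$ is an excellent henselian discrete valuation ring. Its residue field is $K(x)$, in which $n$ is invertible. Every divisorial $v'\in\Omega(F'/E_y)$ restricts to a prime divisor $w$ of $F/K$, and $F_w\subset F'_{v'}$. By Proposition~\ref{prop.horizontal}, $\alpha$ vanishes over $F'_{v'}$. So $\alpha_{F'}=0$ by $(B_{e-1})$.
\end{proof}

\begin{remark}
Theorem~\ref{thm.main} fails for $m=e\geq 1$ and $n>1$. Let $K$ be complete, and let $C=\mathbb G_m/q^\Z$ be a Tate curve. Let $\chi\in H^1(K(C),\Z/n\Z)$ be the class of the covering $\mathbb G_m/q^{n\Z}\to C$. This is a connected topological covering of Berkovich spaces, so $\chi$ is nonzero but vanishes at every element of $\Omega(K(C)/K)$. Over $F=K(C)(t_2,\dots,t_e)$ the class
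\[
\chi\cup\{t_2,\dots,t_e\}\in H^e(F,e-1)
\]
vanishes over all $F_v$. It is nonzero, as one sees by taking residues.
\end{remark}

\begin{remark}
If $K$ is $p$-adic and $p\mid n$, Theorem~\ref{thm.main} applies but Theorem~\ref{thm.div} does not. In particular we do not prove the $p$-primary part of Kato's conjecture. Nor do we treat logarithmic de Rham--Witt coefficients when $K$ has characteristic $p$.
\end{remark}

\section{Local fields of a model, norms and quadratic forms}\label{sec.appl}

We keep the assumptions of Theorem~\ref{thm.main} on $K$, $F$ and $e$.

\subsection{Points of the special fibre}
Assume that $K$ is discretely valued, and let $X$ be a normal proper model of $F$ over its valuation ring. For a point $x$ of the special fibre $X_s$ put $F_x=\Frac(\cO^h_{X,x})$. In the notation of \cite{KZ} this is the field $k(P)$ of the chain $P$ formed by $x$ and the generic point. The following statement extends the principle of \cite{HHK} for the points of the special fibre to all dimensions.

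\begin{corollary}
For $m>e$ and any $n$ invertible in $K$, the map
\[
H^m(F,m-1)\to\prod_{x\in X_s}H^m(F_x,m-1)
\]
is injective.
\end{corollary}

\begin{proof}
Every $v\in\Omega(F/K)$ has a centre $x\in X_s$, and then $F_x$ embeds into $F_v$ over $F$.
\end{proof}

\subsection{Norms}
In this subsection $\ell$ is a prime invertible in $K$, and we take $n=\ell$.

\begin{corollary}[Hasse norm theorem]
Let $L/F$ be cyclic of degree $\ell$ and let $j\geq e$. An element $\xi\in K^M_j(F)$ is a norm from $K^M_j(L)$ if and only if it is a norm from $K^M_j(L\otimes_FF_v)$ for every $v\in\Omega(F/K)$.
\end{corollary}

\begin{proof}
Let $\chi\in H^1(F,\Z/\ell\Z)$ define $L$. Then $\xi$ is a norm if and only if $\chi\cup\xi=0$ in $H^{j+1}(F,j)$. This follows from \cite[Proposition 5.2]{V1}, the norm residue theorem and a transfer argument. The same criterion holds over each $F_v$. Apply Theorem~\ref{thm.main} with $m=j+1$.
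\end{proof}

\begin{corollary}
Let $e\leq 2$ and let $A$ be a central simple $F$-algebra of degree $\ell$. An element $a\in F^\times$ is a reduced norm of $A$ if and only if it is a reduced norm of $A\otimes_FF_v$ for every $v\in\Omega(F/K)$.
\end{corollary}

\begin{proof}
By \cite[Theorem 12.2]{MS}, $a$ is a reduced norm if and only if $\{a\}\cup[A]=0$ in $H^3(F,2)$. The same holds over each $F_v$.
\end{proof}

\subsection{Quadratic forms}
Assume that $K$ does not have characteristic $2$. Its residue field may have characteristic $2$. Let $I(F)$ be the fundamental ideal of the Witt ring.

\begin{corollary}
The map $I^{e+1}(F)\to\prod_{v\in\Omega(F/K)}W(F_v)$ is injective. In particular, an $m$-fold Pfister form with $m>e$ is isotropic over $F$ if and only if it is isotropic over all $F_v$. If $e\leq 2$, two octonion algebras over $F$ are isomorphic if and only if they are isomorphic over all $F_v$.
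\end{corollary}

\begin{proof}
Let $m>e$, and let $\varphi\in I^m(F)$ be hyperbolic over all $F_v$. We have $I^m(F)/I^{m+1}(F)\cong H^m(F,\Z/2\Z)$ by \cite{OVV,V1}. So Theorem~\ref{thm.main} gives $\varphi\in I^{m+1}(F)$. Repeating the argument, we find that $\varphi$ lies in all powers of $I(F)$. Hence $\varphi=0$ by \cite{AP}. For the remaining assertions, recall that an isotropic Pfister form is hyperbolic, and that an octonion algebra is determined by its norm form, which is a $3$-fold Pfister form.
\end{proof}

\end{document}
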